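# Anderson localization of a quantum particle in a 2D lattice in crossed fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a charged particle on the square lattice in a perpendicular magnetic field, an in-plane electric field and a random potential. Without disorder, and with the electric field along an axis, we prove that every wave packet spreads ballistically and that none moves rigidly with the drift velocity. We then prove that disorder of any strength ends both the drift and the spreading. All states are exponentially and dynamically localized, for every magnetic flux and every nonzero electric field, whatever its direction. For a field along an axis we also find the scaling law of the localization length. Outside a discrete set of energies in the clean spectrum, it is asymptotic to $1/(\Gamma\epsilon^2)$ as the disorder strength $\epsilon$ tends to zero. The constant $\Gamma$ is a Lyapunov exponent of a matrix diffusion, and it is positive for any number of open channels.

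## I. Introduction

Synthetic gauge fields for cold atoms allow the study of a lattice particle in crossed electric and magnetic fields far from linear response. Kolovsky and Mantica [1] analyzed this problem for an electric field along a lattice axis. They found that special wave packets drift when the field is below a critical value, and that all others spread ballistically. Their simulations also indicated that on-site disorder eventually stops both motions. They left three questions open: a rigorous theory of this localization, the scaling law of the localization length, and the case of an arbitrary field direction.

The clean problem was pursued in Refs. [2], where the spectrum was argued to be continuous for rational directions and pure point for irrational ones. At zero flux, Gao, Li and Sun [3] recently proved that localization survives small, logarithmically decaying potentials for most directions. They list non-decaying random potentials among the open cases.

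With neither field present, a recent preprint [4] obtains pure point spectrum for uniformly distributed disorder of any strength, but claims neither exponential nor dynamical localization. With a magnetic field alone, complete dynamical localization is false in general, because of the quantum Hall transitions [5].

The electric field confines a state of given energy to the vicinity of a line, which suggests an analogy with strips. The theory of strips [6], and their weak-disorder analysis [7,8], rely on finite transfer matrices. Here there are infinitely many channels, and for an irrational direction the problem at fixed energy is not stationary along the line. We overcome both difficulties. The result is an answer to the first question for all field directions, and to the second in the geometry of Ref. [1].

Section II defines the model and states the results. Section III treats the clean lattice. In Sec. IV we prove localization, starting from a zero–one law for the transmission through the infinite lattice. In Sec. V we eliminate the closed channels and derive the scaling law.

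## II. The Hamiltonian model and the main results

We label sites by $r=(l,m)$ and call the set of sites with a given $l$ a column. The Hamiltonian is

$$
\begin{aligned}(H\psi)_{l,m}={}&-\frac{J_x}{2}(\psi_{l+1,m}+\psi_{l-1,m})-\frac{J_y}{2}\left(e^{i2\pi\alpha l}\psi_{l,m+1}+e^{-i2\pi\alpha l}\psi_{l,m-1}\right)\\&+(\mathbf F\cdot r+\epsilon V_r)\psi_{l,m}.\end{aligned}\tag{1}
$$

Here $J_x,J_y>0$, the flux $\alpha$ is any real number, and $\mathbf F\ne0$. The $V_r$ are independent and identically distributed, with $|V_r|\le1$. The disorder average is $\mathbb E$. The letters $C,c,\mu$ denote positive constants that may change from line to line.

A magnetic translation by $n\in\mathbb Z^2$ turns $H(V)$ into $H(\tau_nV)+\mathbf F\cdot n$, where $(\tau_nV)_r=V_{r+n}$.

For $\mathbf F=(0,F)$ with $F>0$, extracting the factor $e^{-i2\pi\alpha lm}$ from $\psi$ makes the clean Hamiltonian $H_0$ invariant along $x$. On Bloch waves $e^{i\kappa l}\varphi(m)$ it acts as

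$$
(h(\kappa)\varphi)(m)=-\frac{J_y}{2}[\varphi(m+1)+\varphi(m-1)]+[Fm-J_x\cos(\kappa-2\pi\alpha m)]\varphi(m).\tag{2}
$$

The eigenvalues $E_\nu(\kappa)$ of $h(\kappa)$ are the Landau–Stark bands.

**Theorem 1.** *Let $\mathbf F=(0,F)$ and $\epsilon=0$. Then $E_\nu(\kappa)=F\nu+e(\kappa-2\pi\alpha\nu)$, with $e$ analytic, $2\pi$-periodic and non-constant. The spectrum is purely absolutely continuous. For every initial state, the distribution of $l/t$ converges as $t\to\infty$ to an absolutely continuous law. For an incoherent packet with any envelope, this is the law of $e'(\kappa)$ with $\kappa$ uniformly distributed.*

Thus the drift found in Ref. [1] is never exact, as was anticipated there. The next two theorems are our main results.

**Theorem 2.** *Suppose that $V_r$ has a bounded density whose support contains an interval. For every $\alpha$, every $\mathbf F\neq0$ and every $\epsilon>0$ there are $C,\mu>0$ such that*

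$$
\mathbb E\sup_{|f|\le1}|\langle r|f(H)|r'\rangle|\le Ce^{-\mu|r-r'|}\qquad(r,r'\in\mathbb Z^2),\tag{3}
$$

*where the supremum is over Borel functions.*

By standard arguments [17], the spectrum is then almost surely pure point, with exponentially decaying eigenfunctions. Taking $f(H)=e^{-iHt}$ shows that all position moments of a finitely supported initial packet stay bounded for all time.

For $\mathbf F=(0,F)$, call an energy $E$ *regular* if it lies in the clean spectrum and is not a critical value of any band. The critical values form a discrete set. At a regular energy, the equation $E_\nu(\kappa)=E$ has finitely many solutions, the *open channels*. We denote their quasimomenta, real normalized eigenvectors and velocities by $\kappa_j$, $\varphi_j$ and $v_j$. Since the bands are periodic, $N\ge1$ velocities are positive and $N$ are negative.

**Theorem 3.** *Let $\mathbf F=(0,F)$, let $E$ be regular, and let $V_r$ have mean zero and variance $\sigma^2>0$. No density is required. There is $\beta>0$ such that, for small $\epsilon$, the solutions of $H\psi=E\psi$ whose column norms are $O(e^{2\beta|l|})$ form a space of dimension $2N$. Their growth along $x$ is almost surely governed by non-random Lyapunov exponents $\pm\gamma_1,\dots,\pm\gamma_N$, with $\gamma_1\ge\dots\ge\gamma_N\ge0$. The localization length $\xi=1/\gamma_N$ satisfies*

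$$
\lim_{\epsilon\to0}\epsilon^2\xi=\frac1{\Gamma(E)},\qquad0<\Gamma(E)<\infty .\tag{4}
$$

*Here $\Gamma(E)$ is the smallest positive Lyapunov exponent of the diffusion (20) below. If $N=1$ and $2(\kappa_1-\kappa_2)\notin2\pi\mathbb Z$, then*

$$
\Gamma(E)=\frac{\sigma^2}{2|v_1v_2|}\sum_m\varphi_1(m)^2\varphi_2(m)^2.\tag{5}
$$

The law (4) needs no non-resonance condition on the $\kappa_j$. It holds both below and above the critical field of Ref. [1].

## III. Quantum analysis of the clean system

### A. Landau–Stark states

The operator $h(\kappa)$ has compact resolvent. Its eigenvalues are simple, because the Wronskian of two square-summable solutions is constant and tends to zero. They therefore depend analytically on the point $(J_x\cos\kappa,J_x\sin\kappa)$ of the plane.

At the origin of this plane the eigenvalues form the Wannier–Stark ladder $F\nu$. Continuation from there labels the bands and shows that they are periodic. The shift $m\to m+1$ gives

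$$
E_\nu(\kappa)=F\nu+e(\kappa-2\pi\alpha\nu),\qquad \varphi_\nu(\kappa;m)=\pm\varphi_0(\kappa-2\pi\alpha\nu;m-\nu),\tag{6}
$$

with $e=E_0$.

To exclude flat bands we use complex quasimomenta, following Thomas [9]. If $e\equiv E$, the analytic Fredholm theorem makes $h(\kappa)-E$ non-invertible for all complex $\kappa$. For $\kappa=k+is$ its diagonal entries are

$$
d_m=Fm-E-J_x\cos\theta_m\cosh s+iJ_x\sin\theta_m\sinh s,\qquad\theta_m=k-2\pi\alpha m.
$$

Let $s$ be large. If $|d_m|\le2J_y$, then $\sin\theta_m=O(e^{-s})$, and hence $|Fm-E|=J_x\cosh s+O(1)$. Only a bounded number of integers $m$ satisfy the last condition, and each excludes a set of $k$ of measure $O(e^{-s})$.

So for some $k$ we have $|d_m|>2J_y$ for all $m$. The hopping term has norm $J_y$, so $h(\kappa)-E$ is invertible, a contradiction. The bands are thus analytic and non-constant, and the spectrum is purely absolutely continuous.

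### B. Drift and ballistic spreading

Multiplication by $e^{isl/t}$ shifts $\kappa$ by $s/t$. On the band $\nu$, the operator $e^{iH_0t}e^{isl/t}e^{-iH_0t}$ therefore converges strongly to multiplication by $e^{isE_\nu'(\kappa)}$, as in Ref. [10].

For a state with band amplitudes $c_\nu(\kappa)$, the limit law of $l/t$ is thus the image of the measure $|c_\nu(\kappa)|^2d\kappa/2\pi$ under $(\nu,\kappa)\mapsto E_\nu'(\kappa)$. It is absolutely continuous, since $e'$ is analytic and non-constant.

For a state on a single site, $|c_\nu(\kappa)|^2=\varphi_\nu(\kappa;m)^2$. Substituting (6), shifting $\kappa$ and summing over $\nu$ gives the law of $e'(\kappa)$. An incoherent packet is a mixture of such states. This proves Theorem 1.

## IV. Localization in the disordered lattice

After exchanging the axes if necessary, we may assume $F_y\ne0$. In this section we choose units with $J_x=2$ and absorb $\epsilon$ into $V$.

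For an interval $\Lambda$ of columns, let $H_\Lambda$ be the restriction of $H$ and $G_\Lambda(z)=(H_\Lambda-z)^{-1}$. We write $G_\Lambda(r,r')$ for matrix elements and $G^{jk}_\Lambda$ for the block between columns $j$ and $k$. The resolvent identity gives

$$
\begin{aligned}G^{jk}_{[a,b]}&=G^{jn}_{[a,b]}\,G^{n+1,k}_{[n+1,b]}&&(j\le n<k),\\ G^{jk}_{[a,b]}&=G^{j,n-1}_{[a,n-1]}\,G^{nk}_{[a,b]}&&(j<n\le k).\end{aligned}\tag{7}
$$

Each column is infinite. Nevertheless $G_\Lambda$ is compact for finite $\Lambda$, because $F_y\neq0$.

### A. Transmission through the infinite lattice

We first show that the transmission cannot depend on any finite set of potentials. Being rational in them, it can then be evaluated at arbitrarily high walls, although the disorder is bounded. The first idea is in the spirit of Kotani theory [11]. Large potentials were used for related purposes in Refs. [12,13].

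If $P$ projects on finitely many columns, then $B=(H_\Lambda^2+1)^{-1/2}P$ is Hilbert–Schmidt, and

$$
PG_\Lambda(z)P=P(H_\Lambda+z)(H_\Lambda^2+1)^{-1}P+(1+z^2)B^*G_\Lambda(z)B .
$$

By the Birman–Entina theorem [14], for almost every $E$ the operator $B^*G_\Lambda(E+i0)B$ exists as a Hilbert–Schmidt limit and has trace-class imaginary part. Hence all blocks have norm limits at $E+i0$ for almost every $E$. In particular, the operators

$$
M_-^a=G^{aa}_{(-\infty,a]}(E+i0),\qquad M_+^b=G^{bb}_{[b,\infty)}(E+i0)
$$

are bounded, with non-negative trace-class imaginary parts. Put $M_-=M_-^{-2}$ and $M_+=M_+^2$.

**Lemma 1.** *Let $V_r$ be bounded and have a density. For almost every $(V,E)$, either $\operatorname{Im}M_-=0$ or $\operatorname{Im}M_+=0$.*

*Proof.* With $G=G_{\mathbb Z}(E+i0)$ and $a\le b$, define the transmission, as in Ref. [15], by

$$
\mathcal T(V,E)=\operatorname{tr}\left[\operatorname{Im}M_-^{a-1}\;G^{ab}\;\operatorname{Im}M_+^{b+1}\;(G^{ab})^*\right].\tag{8}
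$$

Equation (7) gives $G^{a,b+1}=G^{ab}M_+^{b+1}$. Let $H_b$ denote the restriction of $H$ to column $b$. The recursion $M_+^{b}=(H_b-E-M_+^{b+1})^{-1}$ gives

$$
\operatorname{Im}M_+^{b}=M_+^{b}\,\operatorname{Im}M_+^{b+1}\,(M_+^{b})^* .
$$

So (8) does not depend on $b$, and likewise not on $a$. It follows that

$$
\mathcal T(V,E)=\mathcal T(\tau_nV,E-\mathbf F\cdot n).\tag{9}
$$

In every field direction there are lattice vectors with $|n|\to\infty$ and $\mathbf F\cdot n\to0$. On a bounded energy interval, approximate $\arctan\mathcal T$ in $L^1$ by a function $g(V,E)$ that is continuous and involves finitely many potentials. By (9), $g(\tau_nV,E)$ is asymptotically as good an approximation.

For large $|n|$, this translate does not involve the potentials in any prescribed finite set $\Omega$. Therefore $\mathcal T$ is, almost everywhere, independent of the potentials in $\Omega$.

Now take $a=-1$ and $b=1$. The block of $G$ on the three central columns is the inverse of

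$$
K=H_{[-1,1]}-E-(M_-\oplus0\oplus M_+).
$$

Let $U$ be a real potential supported in a finite subset $\Omega$ of these columns. Then $K+U$ is invertible exactly when $p(U)=\det(1+G_{\Omega\Omega}U)\neq0$.

Define $\mathcal T_U$ by (8), with $(K+U)^{-1}$ in place of $G$. The finite-rank resolvent formula shows that $|p(U)|^2(\mathcal T_U-\mathcal T)$ is a polynomial in $U\in\mathbb R^\Omega$. For almost every $(V,E)$ it vanishes on a set of positive measure, hence identically. There are countably many $\Omega$. So $\mathcal T_U=\mathcal T$ for *all* finitely supported real $U$ for which $K+U$ is invertible, however large $U$ is.

Let $\mathcal P$ be a finite set of sites in the three columns for which $K_{\mathcal{PP}}$ is invertible. For each $u>0$ choose a finitely supported $U$, zero on $\mathcal P$, such that

$$
|\mathbf F\cdot r+V_r+U_r-E|\ge u\qquad(r\notin\mathcal P).
$$

All the other terms of $K$ are bounded. By the Schur complement formula, $(K+U)^{-1}\to K_{\mathcal{PP}}^{-1}\oplus0$ in norm as $u\to\infty$. The choice $\mathcal P=\emptyset$ gives $\mathcal T=0$.

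Suppose that neither imaginary part vanishes. Then $\operatorname{Im}M_-(m,m)>0$ and $\operatorname{Im}M_+(m',m')>0$ for some $m,m'$. Let $\mathcal P$ be the path

$$
(-1,m),\ (0,m),\ \dots,\ (0,m'),\ (1,m').
$$

The matrix $K_{\mathcal{PP}}$ is tridiagonal with nonzero hoppings, and its imaginary part is strictly negative at the two ends and zero elsewhere. A null vector would vanish at the ends and hence everywhere, so the matrix is invertible.

The corner entry $g_0$ of its inverse is a product of hoppings divided by the determinant, so $g_0\ne0$. This gives

$$
\mathcal T=\operatorname{Im}M_-(m,m)\,|g_0|^2\,\operatorname{Im}M_+(m',m')>0,
$$

a contradiction. ∎

### B. Fractional moments

We now work at real energies in finitely many columns. A given energy is then almost surely not an eigenvalue.

We use the Aizenman–Molchanov bound [16]. For a bounded density and $0<s<1$, the average of $|G_\Lambda(r,r')|^s$ over $V_r$ and $V_{r'}$ alone is bounded by a constant, uniformly in $\Lambda$, $E$ and all other potentials. Let $C_0$ be this constant for $s=1/2$.

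Put $\rho_r=(1+|\mathbf F\cdot r-E|)^{-2}$. The sum of $\rho_r$ over a column is bounded uniformly in the column and in $E$, and $\int\rho_r\,dE=2$.

For $r\neq r'$, the equation for the Green function gives

$$
|G_\Lambda(r,r')|\le C\rho_r^{1/2}\max_{|p-r|\le1}|G_\Lambda(p,r')|.
$$

Apply this four times in each argument. For $|r-r'|>8$ we obtain

$$
|G_\Lambda(r,r')|\le C\rho_r^2\rho_{r'}^2\max_{|p-r|,|p'-r'|\le4}|G_\Lambda(p,p')|,\qquad \mathbb E|G_\Lambda(r,r')|^{1/2}\le C\rho_r\rho_{r'}.\tag{10}
$$

These bounds also hold for restrictions to finite rectangles.

For $b-a>8$ define

$$
S_E(a,b)=\sum_{r\in\text{col. }a}\ \sum_{r'\in\text{col. }b}|G_{[a,b]}(r,r';E)|^{1/2},\qquad\mathcal F_E(a,b)=\mathbb E\,S_E(a,b).
$$

By (10), $\mathcal F_E\le C$. By (7),

$$
G^{ab}_{[a,b]}=G^{a,j-1}_{[a,j-1]}\,G^{jj}_{[a,b]}\,G^{j+1,b}_{[j+1,b]}.
$$

The outer factors are independent of each other and of column $j$. Averaging first over that column, as in the finite-volume criteria of Ref. [16], gives

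$$
\mathcal F_E(a,b)\le C_0\,\mathcal F_E(a,j-1)\,\mathcal F_E(j+1,b).\tag{11}
$$

It therefore suffices to show that $\mathcal F_E$ becomes small, at no matter how slow a rate.

**Lemma 2.** *Let $V_r$ be bounded, with a bounded density. For every open interval $I$ and every $\delta>0$ there are $E\in I$ and $b>a+8$ with $\mathcal F_E(a,b)<\delta$.*

*Proof.* The operators $M_\pm$ are independent. By Lemma 1, there is $E_0\in I$ at which one of them has zero imaginary part almost surely. Say it is $M_+$; the other case is the mirror image.

Let $P_b$ project on column $b$, and put

$$
\tilde G_b(z)=(H_{[2,b]}-iP_b-z)^{-1}.
$$

This operator has no real poles. Indeed, an eigenvector with real eigenvalue would vanish on column $b$, and then on all columns.

Fix $r$ in column 2. For real $E$,

$$
y_b(r,E):=\sum_{p\in\text{col. }b}|\tilde G_b(r,p;E)|^2=\operatorname{Im}\tilde G_b(r,r;E).
$$

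The right side extends to a non-negative harmonic function in the upper half-plane, which dominates the Poisson integral of its boundary values. Thus

$$
\frac1{2\eta}\int_{E_0-\eta}^{E_0+\eta}y_b(r,E)\,dE\le\pi\operatorname{Im}\tilde G_b(r,r;E_0+i\eta).
$$

As $b\to\infty$, the right side tends to $\pi\operatorname{Im}G_{[2,\infty)}(r,r;E_0+i\eta)$. This in turn tends to zero almost surely as $\eta\to0$.

By a diagonal argument we can choose $\eta_n\to0$ and $b_n\to\infty$ with the following property. If $E_n$ is uniform in $[E_0-\eta_n,E_0+\eta_n]$ and independent of $V$, then $y_{b_n}(r,E_n)\to0$ in probability for every $r$.

For $r'$ in column $b$, the resolvent identity gives

$$
|G_{[2,b]}(r,r')|\le y_b(r,E)^{1/2}\Big(1+\sum_{p\in\text{col. }b}|G_{[2,b]}(p,r')|\Big).
$$

By (10) and the Aizenman–Molchanov bound, the square root of the bracket has bounded mean, uniformly in $E$, $b$ and $r'$. Hence $G_{[2,b_n]}(r,r';E_n)\to0$ in probability, uniformly in $r'$.

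The moments of order $3/4$ are bounded, so the moment of order $1/2$ is at most some $\delta_n(r)\to0$. By (10) it is also at most $C\rho_r\rho_{r'}$, with the weights evaluated at $E_0$. Its sum over $r'$ is therefore at most $C\min\{\delta_n(r)^{1/2},\rho_r\}$.

Dominated convergence in $r$ shows that the mean of $\mathcal F_{E_n}(2,b_n)$ tends to zero. ∎

### C. Barriers and exponential decay

Fix $\delta>0$. Call a block of columns $[a,b]$ a *barrier* at energy $E$ if $S_E(a,b)<\delta$. We show that barriers occur at every energy.

Let the support of the disorder contain $[v_0-2d,v_0+2d]$, and fix $E$. Apply Lemma 2 to the uniform law on $[v_0-d,v_0+d]$ and to $I=(E-d,E+d)$. This yields a potential $v$ that makes some block a barrier at an energy $E'\in I$ which is not an eigenvalue. The potential $v+E-E'$ lies in the support of the true disorder and has the same Green function at $E$.

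At this point, $S_E(a,b)$ is jointly continuous in the energy and in the potential, the latter in the product topology. To see this, note that the resolvent is compact, so bounded pointwise convergence of potentials implies norm convergence of resolvents. The first bound in (10) then dominates the series.

So the block is a barrier on an event of positive probability, for all energies near $E$. Cover $[0,|F_y|]$ by finitely many such neighbourhoods and use magnetic translations. We obtain $\ell$ and $p_0>0$ such that, for every real $E$, every window of $\ell$ columns has in its interior a deterministic block that is a barrier with probability at least $p_0$.

Let $[a,b]$ contain $n$ disjoint windows, and condition on the potentials in their $n$ blocks. Suppose that one of these, $[j+1,k-1]$, is a barrier. By (7),

$$
G^{ab}_{[a,b]}=G^{aj}_{[a,b]}\;G^{j+1,k-1}_{[j+1,k-1]}\;G^{kb}_{[j+1,b]}.\tag{12}
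$$

None of the columns $a,j,k,b$ has been conditioned on. Average first over columns $a$ and $j$, which enter only the first factor, and then over columns $k$ and $b$. This bounds the conditional half-moment of each entry by $C_0^2\delta$.

The probability that there is no barrier is at most $(1-p_0)^n$. In that case the bound $C_0$ still applies. Thus, for $r$ in column $a$ and $r'$ in column $b$,

$$
\mathbb E|G_{[a,b]}(r,r')|^{1/2}\le C_0^2\delta+C_0(1-p_0)^n .
$$

Since $\delta$ is arbitrary, this and (10) show that $\mathcal F_E(a,a+L)\to0$ as $L\to\infty$, uniformly in $E$ and $a$. Iterating (11) gives

$$
\mathcal F_E(a,b)\le Ce^{-\mu(b-a)}.
$$

Now let $r=(l,m)$ and $r'=(l',m')$ lie anywhere in a finite interval $\Lambda$ of columns, with $l'-l>10$. Factorize as in (12), with middle block $[l+1,l'-1]$. The same averaging gives

$$
\mathbb E|G_\Lambda(r,r')|^{1/2}\le C_0^2\,\mathcal F_E(l+1,l'-1).
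$$

Take the geometric mean with (10) and integrate over the energy:

$$
\int_{\mathbb R}\mathbb E|G_\Lambda(r,r';E)|^{1/2}dE\le Ce^{-\mu|l-l'|}.\tag{13}
$$

Let $Q(r,r')$ denote the supremum in (3). For a finite Hermitian matrix plus independent potentials with a bounded, compactly supported density, Aizenman's estimate [17] states that

$$
\mathbb E\,Q(r,r')\le C\Big(\int_{\mathbb R}\mathbb E|G(r,r';E)|^{1/2}dE\Big)^{2/3},
$$

where $C$ depends only on the density.

Apply this to the rectangles $\Lambda\times[-n,n]$. As $n\to\infty$, their Green functions converge almost surely at each energy. The bounded $3/4$-moments and (10) show that the integral converges to the one in (13).

The quantity $Q$ is lower semicontinuous under strong resolvent convergence [17]. Letting $n\to\infty$ and then $\Lambda\uparrow\mathbb Z$, Fatou's lemma gives $\mathbb E\,Q(r,r')\le Ce^{-\mu|l-l'|}$ for the full lattice.

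Decay along the field is deterministic. The vector $(H-\mathbf F\cdot r)^k|r\rangle$ is supported within distance $k$ of $r$, so its norm is at most $(C+|\mathbf F|k)^k$. By Chebyshev's inequality with $k$ proportional to $R$, the spectral measure of $|r\rangle$ gives weight at most $Ce^{-cR}$ to the set $|E-\mathbf F\cdot r|\ge R$.

Split $f$ at the energy midway between $\mathbf F\cdot r$ and $\mathbf F\cdot r'$. The Cauchy–Schwarz inequality then gives

$$
Q(r,r')\le Ce^{-c|\mathbf F\cdot(r-r')|}.
$$

Since $|r-r'|\le C(|l-l'|+|\mathbf F\cdot(r-r')|)$, the two bounds together prove Theorem 2.

## V. Scaling law for the localization length

### A. Elimination of the closed channels

We return to $\mathbf F=(0,F)$ and the gauge of Eq. (2), and regard $\psi$ as a sequence of columns $\psi_l\in\ell^2(\mathbb Z)$. The $\kappa_j$ are distinct modulo $2\pi$, since $h$ has simple spectrum. List the positive velocities first, and put

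$$
D=\operatorname{diag}(e^{i\kappa_j}),\qquad\Theta=\operatorname{diag}(\operatorname{sign}v_j),\qquad\Phi=\big(\varphi_1/\sqrt{|v_1|},\dots,\varphi_{2N}/\sqrt{|v_{2N}|}\big).
$$

Let $U(N,N)$ be the group that preserves the form $\langle\mathbf a,\mathbf b\rangle=\mathbf a^*\Theta\mathbf b$. Orthogonality in $\mathbb C^{2N}$ will always refer to this form.

In some strip $|\operatorname{Im}\kappa|\le3\beta$, the only singularities of $(h(\kappa)-E)^{-1}$ are simple poles at the $\kappa_j$, with residues $\varphi_j\varphi_j^*/v_j$. Hence

$$
(h(\kappa)-E)^{-1}=i\Phi(e^{i\kappa}D^{-1}-1)^{-1}\Theta\Phi^*+\sum_nR_ne^{-i\kappa n},\qquad\|R_n\|\le Ce^{-3\beta|n|}.\tag{14}
$$

Call a sequence *admissible* if $\|\psi_l\|=O(e^{2\beta|l|})$. On such sequences, $e^{i\kappa}$ acts as the shift $l\to l+1$.

The function $\prod_j(e^{i\kappa}-e^{i\kappa_j})(h(\kappa)-E)^{-1}$ is analytic in the strip. Applying it to $(H_0-E)\psi=0$ shows that the admissible free solutions are exactly $\psi_l=\Phi D^l\mathbf a$.

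Next, multiply (14) by $h(\kappa)-E$, which cancels the poles. The resulting identity shows that, for admissible $f$, the sequence $\Phi\mathbf a_l+\sum_nR_nf_{l-n}$ solves $(H_0-E)\psi=f$ whenever $\mathbf a_{l+1}=D(\mathbf a_l+i\Theta\Phi^*f_l)$.

For a bounded potential $U$ with columns $U_l$, the admissible solutions of $(H_0+U-E)\psi=0$ are therefore exactly those of

$$
\psi_l=\Phi\mathbf a_l-\sum_nR_nU_{l-n}\psi_{l-n},\qquad\mathbf a_{l+1}=D(\mathbf a_l-i\Theta\Phi^*U_l\psi_l).\tag{15}
$$

Eliminating $\mathbf a_l$ gives $\psi_l=\Phi D^l\mathbf a_0+(\mathcal KU\psi)_l$. The operator $\mathcal K$ is bounded in both norms

$$
\|\psi\|_\beta=\sup_le^{-\beta|l|}\|\psi_l\|,\qquad\|\psi\|_{2\beta}=\sup_le^{-2\beta|l|}\|\psi_l\|.
$$

For $\|U\|_\infty\le\epsilon$ small, each $\mathbf a_0$ thus determines a unique solution, analytic in $U$. The same holds with any column as origin, so $\mathbf a_{l+1}=A_l(U)\mathbf a_l$, where

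$$
A_l(U)=D\big(1-i\Theta\Phi^*U_l\Phi+O(\epsilon^2)\big),\qquad A_l(U)=D\ \text{ if }U_l=0.\tag{16}
$$

Moreover, $|\mathbf a_l|$ is comparable to $\|\psi_l\|+\|\psi_{l+1}\|$. This follows from (15), because a free solution that vanishes on two adjacent columns is zero.

Suppose that $U$ and $U'$ agree on the columns $|l|\le d$, and let $\psi,\psi'$ be the solutions with the same $\mathbf a_0$. Then

$$
\|\psi-\psi'\|_{2\beta}\le C\|(U-U')\psi'\|_{2\beta}\le C\epsilon e^{-\beta d}|\mathbf a_0|.
$$

It follows that $\|A_0(U)-A_0(U')\|\le C\epsilon^2e^{-\beta d}$.

Consider now a product $A_{l'-1}\cdots A_l$ and change $U$ on the columns beyond one of its ends. Move the error in each factor to that end. An error at distance $d$ is conjugated by $d$ matrices, which amplifies it by at most $e^{C\epsilon d}$. The errors are summable, so the product changes only by a factor $1+O(\epsilon^2)$ at that end, uniformly in its length.

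Let $T_{[l,l')}$ be this product when $U=\epsilon V$ on $[l,l')$ and $U=0$ elsewhere. We have shown that

$$
T_{[l,l'')}=T_{[l',l'')}\,\big(1+O(\epsilon^2)\big)\,T_{[l,l')}.\tag{17}
$$

The current carried by the free solution $\Phi D^l\mathbf a$ is $\langle\mathbf a,\mathbf a\rangle$. The diagonal terms follow from the Feynman–Hellmann formula, and the cross terms vanish because they would oscillate with $l$. Current conservation thus gives $T_{[l,l')}\in U(N,N)$.

Oseledets' theorem applies to the stationary sequence $A_l(\epsilon V)$. Its products differ from $T$ by bounded factors at the ends, so its exponents come in pairs $\pm\gamma_j$, and

$$
\Lambda_k(\epsilon):=\gamma_1+\dots+\gamma_k=\lim_{n\to\infty}\frac1n\mathbb E\log\|\wedge^kT_{[0,n)}\|.\tag{18}
$$

This proves the first part of Theorem 3.

### B. The diffusion limit

Limits of the following kind were obtained for finite strips in Refs. [8]. Define

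$$
X_w=-iw\langle w,\cdot\,\rangle,\qquad w_{l,m}=\Theta D^{-l}\Phi^*\delta_m,\qquad W_l=D^{-l}T_{[0,l)}.
$$

The estimates leading to (17) also hold for complex $\epsilon$. So $T_{[0,l+1)}T_{[0,l)}^{-1}$ is analytic and uniformly bounded in a disc of $\epsilon$, and its Taylor expansion gives

$$
W_{l+1}=\Big(1+\epsilon\sum_mV_{l,m}X_{w_{l,m}}+\epsilon^2D^{-l}Q_lD^l+O(\epsilon^3)\Big)W_l.\tag{19}
$$

Here $Q_l$ is a bounded quadratic form in the potentials of columns $0,\dots,l$, built from $\Phi$ and the $R_n$. By (16), it vanishes when column $l$ has zero potential. It is therefore a fixed quadratic form in column $l$, plus a term bilinear in that column and the earlier ones. Its conditional mean given the earlier columns is thus a constant matrix $\bar Q$.

Sum the increments in (19) over $l<t/\epsilon^2$. By the martingale central limit theorem, the first-order terms converge to a Brownian motion $\mathbf B(t)$ in the Lie algebra of $U(N,N)$. Its covariance is given, for real linear functionals $\zeta$, by

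$$
\mathbb E\,\zeta(\mathbf B(1))^2=\sigma^2\lim_{n\to\infty}\frac1n\sum_{l=0}^{n-1}\sum_m\zeta(X_{w_{l,m}})^2 .
$$

The fluctuating part of the second-order terms has variance $O(\epsilon^2)$. Their mean converges to $t\bar Q_{\rm d}$, where $\bar Q_{\rm d}$ is the diagonal part of $\bar Q$.

The driving process is a martingale with bounded variance plus a process of bounded variation. By the Kurtz–Protter stability theorem for stochastic equations [18], $W_{\lfloor t/\epsilon^2\rfloor}$ converges in law to the solution of

$$
dW=(d\mathbf B+\bar Q_{\rm d}\,dt)W=(\circ\,d\mathbf B+Y\,dt)W,\qquad W(0)=1,\tag{20}
$$

written in Itô and Stratonovich form.

The increments in (19) are $O(\epsilon)$, with conditional mean $O(\epsilon^2)$. Hence $\mathbb E\|W_l\|^p\le C_pe^{C_p\epsilon^2l}$ for every $p$. The inverse obeys the same bound, because $\|g^{-1}\|=\|g\|$ in $U(N,N)$.

We record three properties of the limit.

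- The law of $\mathbf B$ is invariant under conjugation by $D$.
- The matrix $Y=\bar Q_{\rm d}-\frac12\mathbb E\mathbf B(1)^2$ is therefore diagonal. It is imaginary because $W\in U(N,N)$.
- The covariance of $\mathbf B$ is non-degenerate on the real span $\mathfrak x$ of all the $X_{w_{l,m}}$. Indeed, a non-negative almost periodic sequence with zero mean vanishes identically.

### C. Lyapunov exponents of the diffusion

Let $\Gamma_1\ge\dots\ge\Gamma_{2N}$ be the exponents of (20), and put $\Lambda_k^*=\Gamma_1+\dots+\Gamma_k$. Call a $k$-dimensional subspace $P\subset\mathbb C^{2N}$ *non-negative* if the form is non-negative on it. Let $q_P\in\wedge^k\mathbb C^{2N}$ be a unit vector representing $P$.

Fix $t_0>0$ such that $e^{t_0Y}$ generates a dense subgroup of the torus $\overline{e^{\mathbb RY}}$.

**Lemma 3.** *We have $\Gamma_N>0$. For $k=N-1$ and $k=N$,*

$$
\inf_{P\text{ non-negative}}\frac1t\,\mathbb E\log\|\wedge^kW(t)\,q_P\|\longrightarrow\Lambda_k^*\qquad(t\to\infty,\ t\in t_0\mathbb N).\tag{21}
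$$

*Proof.* Let $\mathcal G\subset U(N,N)$ be the real Zariski closure of the group generated by $e^{\mathfrak x}$ and $e^{\mathbb RY}$. It is Zariski connected and is normalized by $D$. Let $\mathcal G^\circ$ be its identity component as a Lie group, and $\mathfrak g$ its Lie algebra. Then $X_w\in\mathfrak g$ for every $w$ in the orbit of any $w_{l,m}$.

The support of $W(t_0)$ lies in $\mathcal G$. By the support theorem [19], it contains $e^Xe^{t_0Y}$ for every $X\in\mathfrak x$: apply a large control during a short final time. So the support generates a Zariski dense subgroup of $\mathcal G$.

*Step 1: invariant subspaces.* Choose $m_0$ with $Fm_0>E+J_x+J_y$. No $\varphi_j$ vanishes at $m_0$. Otherwise its restriction to $m>m_0$ would be an eigenvector, with eigenvalue $E$, of a half-line operator that is larger than $E$. By Vandermonde's determinant, the vectors $w_l:=w_{l,m_0}$ span $\mathbb C^{2N}$.

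Let $\mathcal S$ be a $\mathcal G$-invariant complex subspace. Since $X_{w_l}\mathcal S\subset\mathcal S$, each $w_l$ lies in $\mathcal S$ or in $\mathcal S^\perp$. Hence $\mathbb C^{2N}=\mathcal S\oplus\mathcal S^\perp$. So every invariant subspace is non-degenerate and has an invariant complement, and $\mathcal G$ is reductive.

Let $\mathcal S_l$ be the span of the orbit $\mathcal G^\circ w_l$. These invariant subspaces satisfy $\mathcal S_l=D^{-l}\mathcal S_0$. By the preceding paragraph they are pairwise equal or orthogonal, and together they span $\mathbb C^{2N}$.

They all have the same signature, so each has equally many positive and negative directions. They also have the same Lyapunov exponents, because the law of $W$ is invariant under conjugation by $D$.

*Step 2: weights.* Let $\mathfrak a\subset\mathfrak g$ be a maximal split abelian subalgebra. Let $\mathcal V_\chi\subset\mathbb C^{2N}$ be its weight spaces, and $w_\chi$ the components of a vector $w$. The form pairs $\mathcal V_\chi$ only with $\mathcal V_{-\chi}$.

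We use two results on independent products whose law has a finite logarithmic moment and is Zariski dense in a connected reductive real group [20].

(a) There is $\lambda\in\mathfrak a$ at which no root vanishes, such that the Lyapunov exponents in every algebraic representation are the values of its weights at $\lambda$, with multiplicity.

(b) In an irreducible representation, the mean logarithmic growth rate of a unit vector converges to the top exponent, uniformly in the vector.

For $w\in\mathcal G^\circ w_l$, the component of $X_w$ of weight $\chi-\chi'$ belongs to $\mathfrak g$. It acts on $\mathcal V_{\chi'}$ by

$$
v\longmapsto-iw_\chi\langle w_{-\chi'},v\rangle.\tag{22}
$$

*Step 3: zero is not a weight.* The centralizer of $\mathfrak a$ is the sum of $\mathfrak a$ and the Lie algebra of a compact group. It therefore preserves an orthogonal splitting $\mathcal V_0=\mathcal V_0^+\oplus\mathcal V_0^-$ into a positive and a negative definite subspace.

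Let $\pi$ be the projection on $\mathcal V_0$. By (22) with $\chi=\chi'=0$, the rank-one operator $X_{\pi w}$ preserves this splitting. Hence $\pi w\in\mathcal V_0^+\cup\mathcal V_0^-$.

The group $\mathcal G^\circ$ is a connected analytic manifold, so the same alternative holds on the whole orbit of $w_l$. Thus $\pi\mathcal S_l=\mathcal S_l\cap\mathcal V_0$ is definite.

The nonzero weights contribute equally many positive and negative directions to $\mathcal S_l$. By Step 1, $\pi\mathcal S_l=0$ for every $l$, and so $\mathcal V_0=0$.

*Step 4: positivity.* Let $\chi$ be a weight. Some orbit vector has $w_\chi\ne0$, so (22) with $\chi'=-\chi$ shows that $2\chi$ is a root. By (a), $\chi(\lambda)\ne0$.

No exponent vanishes, and the exponents are symmetric, so $\Gamma_N>0$. The sum $\mathcal V_+$ of the weight spaces with $\chi(\lambda)>0$ has dimension $N$.

*Step 5: uniform growth.* Decompose $\wedge^k\mathbb C^{2N}$ into irreducible components. Let $Z$ be the set of non-negative $P$ for which $q_P$ has no part in any component with top exponent $\Lambda_k^*$. By (b) and compactness, (21) follows if $Z$ is empty.

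Suppose it is not. The set $Z$ is compact and $\mathcal G$-invariant. Let $\mathfrak n$ be the sum of the root spaces whose roots are positive at $\lambda$.

The solvable algebra $\mathfrak a+\mathfrak n$ acts with real eigenvalues, and so it fixes some $P\in Z$. To see this, go up a chain of ideals, each of codimension one in the next. At each stage replace $P$ by $\lim_{s\to\infty}e^{sX}P$, where $X$ is the new generator.

This $P$ is spanned by weight vectors. Suppose that it contains $v\ne0$ of weight $-\chi$, with $\chi(\lambda)>0$. Choose an orbit vector $w$ with $\langle w_\chi,v\rangle\neq0$. By (22), $w_\chi\in P$. The vectors $v$ and $w_\chi$ are null and not orthogonal, so they span an indefinite plane. This is impossible, and hence $P\subset\mathcal V_+$.

If $k=N$, then $P=\mathcal V_+$.

If $k=N-1$, then $P$ omits one dimension of a single space $\mathcal V_\chi$. We claim that $\chi(\lambda)=\Gamma_N$. Choose $l$ such that $\mathcal S_l\cap\mathcal V_\chi\not\subset P$. By Step 1, $\mathcal S_l$ has weights $\pm\chi'$ with $\chi'(\lambda)=\Gamma_N$. By analyticity, some $w\in\mathcal G^\circ w_l$ satisfies both $w_\chi\notin P$ and $w_{-\chi'}\ne0$.

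If $\chi(\lambda)>\Gamma_N$, then $\mathcal V_{\chi'}\subset P$, and the operator in (22) comes from $\mathfrak n$. It maps a vector of $P$ to a nonzero multiple of $w_\chi\notin P$. This contradiction proves the claim.

In both cases $q_P$ is a weight vector whose weight has the value $\Lambda_k^*$ at $\lambda$. It cannot lie in a sum of components with smaller top exponents. So $Z$ is empty. ∎

### D. The weak-disorder limit

Fix $t\in t_0\mathbb N$, and put $n=\lfloor t/\epsilon^2\rfloor$ and $T^{(j)}=T_{[jn,(j+1)n)}$. These matrices are independent and identically distributed. Let $k=N-1$ or $k=N$.

Equations (17) and (18) give

$$
n\Lambda_k(\epsilon)\le\mathbb E\log\|\wedge^kT^{(0)}\|+C\epsilon^2 .
$$

For the opposite bound, start from a non-negative subspace $P_0$. Its image $P_j=T_{[0,jn)}P_0$ is non-negative and independent of $T^{(j)}$.

For $g\in U(N,N)$, the function $q\mapsto\log(\|\wedge^kg\,q\|/\|q\|)$ is Lipschitz near the unit sphere, with constant $C\|g\|^{2k}$. By (17), the mean logarithmic growth in each block is therefore at least that produced by $T^{(j)}$ alone, up to an error $C\epsilon^2\mathbb E\|T^{(0)}\|^{2k}$. Summing over the blocks,

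$$
n\Lambda_k(\epsilon)\ge\inf_{P\text{ non-negative}}\mathbb E\log\|\wedge^kT^{(0)}q_P\|-C\epsilon^2\,\mathbb E\|T^{(0)}\|^{2k}.
$$

We have $T^{(0)}=D^nW_n$, and the unitary factor $D^n$ does not affect these norms. Convergence in law and the moment bounds let us pass to the limit $\epsilon\to0$, uniformly in $P$. Thus every limit point of $\Lambda_k(\epsilon)/\epsilon^2$ lies between

$$
\inf_P\frac1t\mathbb E\log\|\wedge^kW(t)q_P\|\qquad\text{and}\qquad\frac1t\mathbb E\log\|\wedge^kW(t)\|.
$$

By Lemma 3, both tend to $\Lambda_k^*$ as $t\to\infty$. Since $\gamma_N=\Lambda_N-\Lambda_{N-1}$, with $\Lambda_0=0$, we obtain $\gamma_N/\epsilon^2\to\Gamma_N>0$. This is (4).

It remains to prove (5). Let $N=1$ and $\mathbf a(t)=W(t)\mathbf a(0)$, with $\mathbf a(0)$ a null vector, so that $|a_1|=|a_2|$ at all times.

Write $\mathbf B$ for $\mathbf B(1)$. When $2(\kappa_1-\kappa_2)\notin2\pi\mathbb Z$, averaging over $l$ gives $\mathbb E\mathbf B_{12}^2=\mathbb E\mathbf B_{11}\mathbf B_{12}=0$. Also, $\mathbf B_{11}$ is imaginary. By Itô's formula, $\log|a_1|$ has the constant drift

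$$
\operatorname{Re}\bar Q_{11}+\tfrac12\mathbb E|\mathbf B_{11}|^2 .
$$

The identity $W^*\Theta W=\Theta$ shows that this equals $\frac12\mathbb E|\mathbf B_{21}|^2$, which is the right side of (5). Null vectors span $\mathbb C^2$, so this drift is the top exponent. The proof of Theorem 3 is complete.

As $F\to\infty$ at $E=F\nu-J_x\cos k$, with $\sin2k\neq0$, the two channels concentrate on one row. Equation (5) then reduces to $\sigma^2/(2J_x^2\sin^2k)$, the familiar coefficient for the one-dimensional Anderson chain. This agrees with the strong-field behaviour expected in Ref. [1].

## VI. Conclusions

With the electric field along an axis, every wave packet in the clean lattice spreads ballistically, and the drift is never exact. Disorder of any strength with a bounded density, supported in a bounded set containing an interval, ends all transport. This holds at every flux and for every nonzero electric field. In particular, an arbitrarily weak electric field removes the dynamical delocalization that accompanies the quantum Hall transitions.

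For a field along an axis, the localization length at regular energies diverges as $1/(\Gamma\epsilon^2)$, with a finite, nonzero $\Gamma$ however many channels are open. The disorder distribution has to be neither continuous nor symmetric for this law to hold.

Two quantitative questions remain. The proof of Theorem 2 gives no estimate of $\mu$, and so does not say how the localization length behaves as $\mathbf F\to0$. Theorem 3 does not cover the critical values of the bands or other field directions, and we have evaluated $\Gamma$ in closed form only for one non-resonant pair of channels.
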